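\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\setlist[enumerate,1]{label=\textit{\alph*)},ref=\textit{\alph*})}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\newcommand\cO{{\mathcal O}}
\newcommand\cF{{\mathcal F}}
\newcommand\cE{{\mathcal E}}
\newcommand\cL{{\mathcal L}}
\newcommand\cV{{\mathcal V}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbf P}}
\newcommand\Sk{\operatorname{Sk}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Dist{\operatorname{Dist}}
\newcommand\ord{\operatorname{ord}}
\newcommand\SL{\operatorname{SL}}

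\begin{document}

\title{Equivariant resolution of singularities in small complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p>0$. We prove that every $G$-variety of complexity at most one, in particular every spherical variety, has an equivariant resolution of singularities. For $p\ge5$ the same holds in complexity two, and in complexity three if the general orbits are spherical. This covers all fourfolds with a non-trivial $G$-action. The main tools are an equivariant local uniformization theorem and, for $p\ge5$, coordinates on an arbitrary $G$-variety in which all invariant valuations are monomial.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$, and let $B$ be a Borel subgroup. The \emph{complexity} $c(X)$ of a $G$-variety $X$ is the transcendence degree of $k(X)^B$ over $k$. Complexity zero means that $X$ is spherical.

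In characteristic zero every $G$-variety has an equivariant resolution of singularities, see \cite{Ko}. For spherical varieties one can even write it down, because the local structure theorem \cite{BLV} reduces the problem to toric varieties. In characteristic $p$ the local structure theorem is available only up to a finite morphism \cite[1.2]{Kn93}. Knop proved in \cite{Kn14a} that for $p\ne2$ the valuation cone of a spherical variety is a Weyl chamber. He obtained completions with the orbit structure of a wonderful variety, but left their smoothness and transversality open. Smooth equivariant compactifications have been constructed for reductive groups \cite{St}, for symmetric varieties with $p\ne2$ \cite{DS}, and for a larger class of spherical spaces \cite{Ta}. When $G$ is a torus, Mart\'inez-N\'u\~nez \cite{MN} recently obtained equivariant resolutions up to complexity three.

Our main result settles the question for all spherical varieties and goes beyond them.

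\begin{theorem}\label{thm:main}
Let $X$ be a $G$-variety and let $Z\subsetneq X$ be a closed $G$-stable subset. Assume one of the following:
\begin{enumerate}
\item\label{it:a} $c(X)\le1$;
\item\label{it:b} $c(X)=2$ and $p\ge5$;
\item\label{it:c} $c(X)\le3$, the general $G$-orbit is spherical, and $p\ge5$.
\end{enumerate}
Then there are a smooth $G$-variety $\widetilde X$ and a projective birational $G$-morphism $\pi:\widetilde X\to X$ such that $\pi^{-1}(Z)$ is a divisor with simple normal crossings.
\end{theorem}

There is no restriction on the dimension of $X$, and no separability is assumed. We do not claim that $\pi$ is an isomorphism over the whole smooth locus of $X\setminus Z$.

\begin{corollary}\label{cor:hom}
Let $H\subseteq G$ be a subgroup scheme with $c(G/H)\le1$, or with $c(G/H)=2$ and $p\ge5$. Then $G/H$ has a smooth projective equivariant compactification whose boundary is a divisor with simple normal crossings.
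\end{corollary}

\begin{corollary}\label{cor:four}
For $p\ge5$, every variety of dimension at most four with a non-trivial action of a connected reductive group has an equivariant resolution of singularities.
\end{corollary}

Part \ref{it:a} is proved in Section~\ref{sec:one}. We make the local uniformization of Abhyankar valuations, due to Knaf and Kuhlmann \cite{KK}, equivariant. Then we patch, using Zariski's compactness argument. The shape of the valuation cone plays no role, so its anomalies for $p=2$ do no harm.

Parts \ref{it:b} and \ref{it:c} rest on the following substitute for the local structure theorem. It holds in every complexity.

\begin{theorem}\label{thm:mono}
Let $p\ge5$, let $X$ be any $G$-variety, and put $K=k(X)^B$. Let $s_1,\dots,s_r$ be $B$-semiinvariant rational functions whose weights form a basis of the weight lattice of $X$. Then there are $t_1,\dots,t_N\in k(X)$ such that $k(X)=K(s,t)$ is purely transcendental over $K$ with basis $s,t$, and every $G$-invariant valuation $v$ satisfies
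\begin{equation}\label{eq:mono}
v\Big(\sum_{i,j}a_{ij}s^it^j\Big)=\min_{i,j}v(a_{ij}s^i),\qquad a_{ij}\in K.
\end{equation}
\end{theorem}

Thus a resolution of a model of $K$ gives a smooth toric fibration birational to $X$. For tori, \cite{MN} also proceeds through toroidal embeddings. For a general $G$ the difficulty is that $G$ does not act on this fibration. In Section~\ref{sec:skeleton} we show that it still yields an equivariant resolution, provided that the retraction onto its skeleton preserves invariant valuations. In Section~\ref{sec:two} we verify this in complexity two by means of the minimal resolution of a surface singularity.

In Section~\ref{sec:examples} we show that Theorem~\ref{thm:mono} fails for $p=2$. We also give a toroidal spherical embedding in characteristic $2$ with a non-normal orbit closure. Whether such embeddings exist was left open in \cite{Kn14b}.

\medskip\noindent{\bf Notation:} Varieties are irreducible and reduced. We write $B=TU$, $L=k(X)$, $K=L^B$, and $L^{(B)}\subseteq L^\times$ for the group of $B$-semiinvariants. The $s_i$ are always as in Theorem~\ref{thm:mono}, so $L^{(B)}$ is generated by $K^\times$ and the $s_i$. Valuations are Krull valuations of $L$ which are trivial on $k$. A valuation $v$ is \emph{invariant} if $v(gf)=v(f)$ for all $g\in G$ and $f\in L$. Its valuation ring is $\cO_v$. If $Y$ is a projective variety with function field $L$, then $\cO_{Y,v}$ is its local ring at the center of $v$.

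\section{Models and invariant valuations}\label{sec:models}

By Sumihiro \cite{Su}, every $G$-variety receives a projective birational $G$-morphism from an open $G$-stable subset of a normal projective $G$-variety. Moreover, every line bundle on a normal $G$-variety has a linearizable power. After a normalized blow-up we may therefore assume, up to the end of Section~\ref{sec:two}, that $X$ is normal and projective, that $\cL$ is an ample $G$-linearized line bundle on $X$, and that $Z$ is the support of an effective Cartier divisor.

A \emph{model} is a normal projective $G$-variety with a birational $G$-morphism to $X$. A \emph{$G$-point} of a model is the generic point of an irreducible closed $G$-stable subset. We use three elementary facts.
\begin{itemize}
\item The center of an invariant valuation is a $G$-point. Every $G$-point other than the generic point is the center of an invariant divisorial valuation, as one sees on the normalized blow-up of its closure.
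\item An open $G$-stable subset containing all $G$-points is the whole model.
\item The group $G(k)$ is generated by tori, so it has no proper subgroup of finite index. Hence a finite $G$-stable set of valuations consists of invariant valuations.
\end{itemize}

Let $\sigma\ne0$ be a section of a linearized line bundle, and let $\langle\sigma\rangle$ be the finite-dimensional $G$-module it generates. If $v$ is invariant, then $g\mapsto v(g\sigma/\sigma)$ is a homomorphism with finite image, hence zero. Thus
\begin{equation}\label{eq:inv}
v(g\sigma/\sigma)=0\ \text{ for }g\in G,\qquad v(\tau/\sigma)\ge0\ \text{ for }\tau\in\langle\sigma\rangle .
\end{equation}

For $f\in L^\times$ choose a presentation $f=\sigma/\sigma'$ by sections of a power of $\cL$. Let $E(f)$ be a finite set of functions of the form $g\sigma/\sigma$ or $g\sigma'/\sigma'$ whose $k$-span contains all of them.

A \emph{local ring of $v$} is the localization, at the center of $v$, of a finitely generated subalgebra of $\cO_v$ with fraction field $L$. Such a ring $R$ is \emph{stable} if $gR=R$ for all $g\in G$. We call $f\in L^\times$ \emph{pure} in $R$ if $gf/f\in R^\times$ for all $g$.

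\begin{lemma}\label{lem:pure}
Let $v$ be invariant, and let $R$ be a local ring of $v$ which contains $E(f)$. Then $f$ is pure in $R$, and $gE(f)\subseteq R$ for all $g\in G$.
\end{lemma}

\begin{proof}
By \eqref{eq:inv}, all $g\sigma/\sigma$ and $g\sigma'/\sigma'$ are units of $R$. Each function in question is a quotient of two of them.
\end{proof}

For a non-zero $G$-submodule $M\subseteq H^0(X,\cL^n)$, let $X[M]$ be the normalized blow-up of its base ideal. If $\sigma\in M$ has minimal value under $v$, then $\cO_{X[M],v}$ is a localization of the normalization of $\cO_{X,v}[M/\sigma]$. The model $X[MM']$ dominates $X[M]$ and is the normalized blow-up of a $G$-stable ideal on it. If $v$ is invariant, $f=\sigma/\sigma'\in\cO_v$ and $M=\langle\sigma\rangle+\langle\sigma'\rangle$, then $f\in\cO_{X[M],v}$. Hence any finite subset of $\cO_v$ lies in some $\cO_{X[M],v}$.

The next lemma is a form of a basic principle of Luna--Vust theory \cite{LV,Kn91}.

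\begin{lemma}\label{lem:gen}
Let $y$ be a $G$-point of a model $X'$, put $R=\cO_{X',y}$, and let $I\ne0$ be a $G$-stable ideal sheaf. There are $n\ge1$ and $h_1,\dots,h_m\in R\cap L^{(B)}$ such that
\[
n\,v(I)=\min_jv(h_j)\quad\text{for all invariant $v$ with }R\subseteq\cO_v .
\]
If the $h_j$ are pure in $R$, then $I^nR$ and $(h_1,\dots,h_m)$ have the same integral closure.
\end{lemma}

\begin{proof}
We use \cite[Thm.~1.1]{Kn91}: a $B$-eigenfunction on a closed $G$-stable subset of an affine $G$-variety has a power which extends to a $B$-eigenfunction.

Choose an ample linearized $\cL'$ on $X'$ such that $M=H^0(X',I\otimes\cL')$ generates $I\otimes\cL'$. Put $A=\bigoplus_nM^n$. For every non-empty closed $G$-stable subset of $\operatorname{Proj}A$, some homogeneous $B$-eigenvector of $A$ of positive degree does not vanish identically on it. By Noetherian induction we find $B$-eigenvectors $\sigma_1,\dots,\sigma_m\in M^n$ with no common zero at a $G$-point of $\operatorname{Proj}A$. After replacing $n$ by a multiple, there is also a $B$-eigensection $\sigma_0$ of $\cL'^n$ which does not vanish at $y$. Put $h_j=\sigma_j/\sigma_0$. The center of $v$ on $\operatorname{Proj}A$ is a $G$-point, so one of the $\sigma_j$ has minimal value in $M^n$. This gives the formula.

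If the $h_j$ are pure, both ideals of $R$ are $G$-stable. Their Rees valuations are then invariant, and the formula applies to all of them.
\end{proof}

\section{Complexity at most one}\label{sec:one}

In this section $p$ is arbitrary. A valuation is \emph{Abhyankar} if its rational rank and the transcendence degree of its residue field add up to $\dim X$. The following theorem holds in any complexity.

\begin{theorem}\label{thm:LU}
Let $v$ be an invariant Abhyankar valuation and let $\cF\subset L^\times$ be finite. There is an $M$ such that $\cO_{X[M],v}$ is regular and has a regular system of parameters consisting of pure elements, in which every $f\in\cF$ is a unit times a Laurent monomial.
\end{theorem}

\begin{proof}
Let $n$ be the rational rank of $v$. By \cite[Thm.~1.1]{KK} there is a regular local ring $R_0$ of $v$, of dimension $n$, with parameters $x_1,\dots,x_n$ in which finitely many prescribed non-zero elements of $\cO_v$ are units times monomials. Prescribing $n$ elements with independent values, we may assume that the $v(x_i)$ are linearly independent.

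Call a basis $x'_1,\dots,x_n'$ of the group generated by the $x_i$ a \emph{refinement} if all $v(x'_i)>0$ and the $x_i$ are monomials in the $x'_j$ with non-negative exponents. Then the localization $R_0'$ of $R_0[x']$ at the center of $v$ is regular with parameters $x'$. Every non-zero element of $R_0$ is a finite sum of units times distinct monomials in $x$. By Perron's algorithm (see \cite{KK}), finitely many Laurent monomials of positive value have non-negative exponents in a suitable refinement. Hence, given a finite subset of $L^\times$, we can choose $x'$ such that its elements are units of $R_0'$ times Laurent monomials, and lie in $R_0'$ whenever they lie in $\cO_v$.

Choose $M_1$ such that $R=\cO_{X[M_1],v}$ contains $R_0$ and all $E(x_i)$. Then choose the refinement such that $R\subseteq R_0'$ and the elements of $\cF$ are units times Laurent monomials. Write $x'_i=\sigma_i/\sigma'_i$, where $\sigma_i,\sigma'_i$ are products of the sections presenting the $x_j$. All $g\sigma_i/\sigma_i$ and $g\sigma_i'/\sigma_i'$ are units of $R$, so the $x'_i$ are pure. Put
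\[
M=M_1\prod_i\big(\langle\sigma_i\rangle+\langle\sigma'_i\rangle\big).
\]
Then $\cO_{X[M],v}$ is a localization of the normalization of $R[x']$. Since $R_0[x']\subseteq R[x']\subseteq R_0'$, it equals $R_0'$.
\end{proof}

From now on let $c(X)\le1$. Let $C$ be the smooth projective curve with function field $K$, or a point if $K=k$. Let $\eta$ be its generic point. If $K\ne k$, fix $z\in K\setminus k$ and replace $X$ by an $X[M]$ on which $z$ or $z^{-1}$ is regular at every $G$-point. By normality, the local ring of a $G$-point $y$ of any model then dominates $\cO_{C,c}$ for a unique scheme point $c\in C$. We say that $y$ \emph{lies over} $c$. We use the same words for $G$-stable prime divisors and for invariant valuations. If $y$ lies over a closed point $c$, so do all $G$-points in its closure.

Let $z_c$ be a uniformizer at the closed point $c$, and put $z_\eta=1$. For each $c\in C$,
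\begin{equation}\label{eq:gens}
L^{(B)}\text{ is generated by }\cO_{C,c}^\times\text{ and }z_c,s_1,\dots,s_r .
\end{equation}

\begin{lemma}\label{lem:Abh}
Every invariant valuation $v$ is Abhyankar.
\end{lemma}

\begin{proof}
Let $v$ lie over $c$. By \eqref{eq:gens} and Lemma~\ref{lem:pure}, there is an $M$ such that in $R=\cO_{X[M],v}$ all semiinvariants are pure and those of value zero are units. The group $v(L^{(B)})$ is free of finite rank, say $n$. Let $\Lambda\subseteq L^{(B)}$ be a subgroup which maps isomorphically onto it.

We may assume that $v$ is non-trivial. Apply Lemma~\ref{lem:gen} to the ideal of the closure of the center of $v$. It shows that the maximal ideal of $R$ is the radical of an ideal generated by finitely many $h_j\in\Lambda$. The algebra $k[h_j]$ has dimension at most $n$, so $\dim R\le n$. Hence the residue field of $v$ has transcendence degree at least $\dim X-n$, while its rational rank is at least $n$. Now Abhyankar's inequality gives the claim.
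\end{proof}

We need some toroidal geometry. A pair $(Y,D)$ is \emph{toroidal at $y$} if, near $y$, the complement of the reduced divisor $D$ is a toroidal embedding without self-intersection. Equivalently, the pair is log regular at $y$ in the Zariski topology. (This is not the meaning of the word in ``toroidal spherical embedding''.) A \emph{monomial} at $y$ is a rational function whose divisor near $y$ is supported in $D$. The following facts are standard, see \cite[Ch.~II]{KKMS} and \cite{Ka}.
\begin{itemize}
\item The toroidal locus is open.
\item The normalized blow-up of a monomial ideal is toroidal with respect to the preimage of $D$, and the Rees valuations of the ideal are monomial valuations.
\item The valuation ideals of a monomial valuation are monomial ideals.
\item On a toroidal pair there is a monomial ideal whose normalized blow-up is smooth, with simple normal crossings boundary.
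\end{itemize}
If $D$ is $G$-stable, then so are its components and strata, and hence all monomial ideals.

\begin{definition}
A $G$-point $y$ of a model $X'$ is \emph{good} if there is a $G$-stable reduced divisor $D$ such that $(X',D)$ is toroidal at $y$ and every element of $L^{(B)}$ is a monomial at $y$.
\end{definition}

\begin{lemma}\label{lem:good}
Let $y$ be good, with $D$ as above.
\begin{enumerate}
\item\label{it:g1} Every proper closed irreducible $G$-stable subset through $y$ is contained in $D$. In particular, near $y$ the divisor $D$ is the union of all $G$-stable prime divisors through $y$.
\item\label{it:g2} Over $\Spec\cO_{X',y}$, the normalized blow-up of any $G$-stable ideal $I\ne0$ is that of a monomial ideal. All its $G$-points above $y$ are good.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gen}, some semiinvariant $h\in\cO_{X',y}$ vanishes on the subset in \ref{it:g1}, and $h$ is a unit off $D$. Monomials are pure because $D$ is $G$-stable. So \ref{it:g2} follows from the last assertion of Lemma~\ref{lem:gen}.
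\end{proof}

\begin{proposition}\label{prop:patch}
Let $\Sigma\subset C$ be a finite set of closed points. There is an $M$ such that all $G$-points of $X[M]$ lying over $\Sigma\cup\{\eta\}$ are good.
\end{proposition}

\begin{proof}
The set of all valuation rings of $L/k$ is compact in the topology induced from $\{0,1\}^L$. Let $\cV$ be the subset of invariant valuations lying over $\Sigma\cup\{\eta\}$. It is defined by the conditions that $gf/f\in\cO_v$ for all $g,f$, and that $\cO_{C,c}\subseteq\cO_v$ for some $c\in\Sigma\cup\{\eta\}$. So it is closed, hence compact.

Let $v\in\cV$. By Lemma~\ref{lem:Abh} we can apply Theorem~\ref{thm:LU} to the set $\cF$ consisting of the $s_i$ and the $z_c$, $c\in\Sigma$. We get a model $X[M_v]$, a $G$-stable divisor $D_v$, and an open neighborhood $U_v$ of the center of $v$ on which the pair is toroidal and the elements of $\cF$ are monomials. By \eqref{eq:gens}, all $G$-points of $U_v$ lying over $\Sigma\cup\{\eta\}$ are good.

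The valuations with center in $U_v$ form an open set. Finitely many of these sets cover $\cV$. Let $M$ be the product of the corresponding $M_v$. Every $G$-point of $X[M]$ over $\Sigma\cup\{\eta\}$ is the center of an element of $\cV$. It is good by Lemma~\ref{lem:good}\ref{it:g2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{it:a}]
By Proposition~\ref{prop:patch} with $\Sigma=\varnothing$, we may assume that all $G$-points of $X$ over $\eta$ are good. Let $D$ be the union of the $G$-stable prime divisors over $\eta$. There are finitely many, since each occurs in the divisor of some $s_i$. The locus where $(X,D)$ is not toroidal is closed and $G$-stable, and it contains no $G$-point over $\eta$. So its components lie over a finite set $\Sigma$ of closed points. Enlarge $\Sigma$ so that every component of $Z$ lies over $\Sigma\cup\{\eta\}$.

Choose $M$ as in Proposition~\ref{prop:patch} for this $\Sigma$, and let $I$ be its base ideal. The model $X[M]$ may be bad over other points of $C$, so we discard part of $I$. Let $I'\subseteq\cO_X$ be the ideal defined by the conditions $w(f)\ge w(I)$, where $w$ runs through those Rees valuations of $I$ which lie over $\Sigma\cup\{\eta\}$. It is coherent and $G$-stable. Let $X'$ be its normalized blow-up. Let $D'$ be the union of the $G$-stable prime divisors of $X'$ which map into $D$ or lie over $\Sigma$. By Lemma~\ref{lem:good}\ref{it:g1}, it contains all $G$-stable prime divisors over $\eta$.

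We claim that $(X',D')$ is toroidal. Let $y'$ be a $G$-point of $X'$, with image $y\in X$.

Suppose that $y$ lies over $\Sigma\cup\{\eta\}$. Every Rees valuation of $I$ whose center specializes to $y$ then lies over $\Sigma\cup\{\eta\}$. So $I'_y$ is the integral closure of $I_y$, and $X'$ agrees with $X[M]$ over $\Spec\cO_{X,y}$. Hence $y'$ is good, and $D'$ contains all $G$-stable prime divisors through $y'$.

Suppose that $y$ lies over another point of $C$. Then $(X,D)$ is toroidal at $y$, and only valuations $w$ over $\eta$ impose conditions on $I'_y$. These are monomial by Lemma~\ref{lem:good}\ref{it:g2}. So $I'_y$ is a monomial ideal, and near $y'$ the divisor $D'$ is the preimage of $D$.

In both cases $(X',D')$ is toroidal at $y'$, which proves the claim. The preimage of $Z$ is a union of components of $D'$. A final normalized blow-up of a monomial ideal gives $\widetilde X$.
\end{proof}

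\section{Monomial coordinates}\label{sec:mono}

From here to the end of Section~\ref{sec:two} we assume $p\ge5$. In this section we prove Theorem~\ref{thm:mono}. For the induction, let $A$ be any graded domain on which $G$ acts rationally, and let $L$ be its field of homogeneous fractions of degree zero. In the application, $A$ is the section ring of $\cL$. Formula \eqref{eq:inv} still holds. By the quotient rule it implies
\begin{equation}\label{eq:der}
v(\xi\varphi)\ge v(\varphi)\quad\text{for $v$ invariant, }\xi\in\operatorname{Lie}G,\ \varphi\in L .
\end{equation}
We use a Chevalley basis. The root subgroup $U_\beta$ acts by $u_\beta(c)=\sum_nc^ne_\beta^{(n)}$. See \cite{Ja} for the distribution algebra $\Dist(G)$.

The first case in the next proof is the classical construction from \cite{BLV}. The second case is special to characteristic $p$.

\begin{lemma}\label{lem:t}
Let $G$ be semisimple and simply connected, with weight lattice $P$. Assume that some weight of $A$ is not in $pP$. Then there are a simple root $\alpha$, a homogeneous $B$-eigenvector $f\in A$, and $f'\in A$ of the same degree, such that $t=f'/f$ has the following properties:
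\begin{enumerate}
\item\label{it:t1} $t$ has weight $-\alpha$;
\item\label{it:t2} $u_\alpha(c)t=t+c$, and $t$ is fixed by $U_\beta$ for all positive roots $\beta\ne\alpha$;
\item\label{it:t3} $v(t)\ge0$ for every invariant valuation $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $U_\beta$ with $\beta>0$, $\beta\ne\alpha$, generate a group which is normalized by $U_{\pm\alpha}$. So its invariants are stable under $e_{\pm\alpha}$. We also use
\begin{equation}\label{eq:Ad}
\operatorname{Ad}(u_\alpha(c))e_{-\alpha}=e_{-\alpha}+ch_\alpha-c^2e_\alpha .
\end{equation}

\emph{First case: some homogeneous $B$-eigenvector $f$ has weight $\lambda\notin pP$.} Choose $\alpha$ with $p\nmid\langle\lambda,\alpha^\vee\rangle$, and put $f'=\langle\lambda,\alpha^\vee\rangle^{-1}e_{-\alpha}f$. Then \ref{it:t1} is clear, \ref{it:t2} follows from \eqref{eq:Ad}, and \ref{it:t3} follows from \eqref{eq:inv}.

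\emph{Second case: all weights of $A^U$ lie in $pP$.} Choose a finite-dimensional homogeneous submodule of $A$ having a weight outside $pP$. Let $\mu$ be maximal among these weights, and let $f'\ne0$ have weight $\mu$. For $\beta>0$ and $n\ge1$, maximality gives
\begin{equation}\label{eq:max}
e_\beta^{(n)}f'\ne0\ \Longrightarrow\ \mu+n\beta\in pP\ \Longrightarrow\ p\nmid n .
\end{equation}
Since $f'$ is not $U$-invariant, $e_\alpha^{(n)}f'\ne0$ for some simple root $\alpha$ and some $n\ge1$.

Suppose that also $e_\beta^{(m)}f'\ne0$ for a positive root $\beta\ne\alpha$ and some $m\ge1$. Then $n\alpha-m\beta\in pP$. Pairing with $\alpha^\vee$ and $\beta^\vee$ gives a linear system for $n,m$ modulo $p$ whose determinant is, up to sign,
\[
4-\langle\alpha,\beta^\vee\rangle\langle\beta,\alpha^\vee\rangle\in\{1,2,3,4\}.
\]
As $p\ge5$, we get $p\mid n$, contradicting \eqref{eq:max}. So $f'$ is fixed by all these $U_\beta$.

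Write $n=n_0+pn_1$ with $0<n_0<p$. Then $e_\alpha^{(n)}=e_\alpha^{(n_0)}e_\alpha^{(pn_1)}$, so $n_1=0$ by \eqref{eq:max}. Hence $f:=e_\alpha f'\ne0$. Both $\mu+\alpha$ and $\mu+n\alpha$ lie in $pP$, which forces $n=1$. Thus $u_\alpha(c)f'=f'+cf$, and $f$ is $U$-invariant. This proves \ref{it:t1} and \ref{it:t2}.

Put $\varphi=e_{-\alpha}t+t^2$. By \eqref{eq:Ad},
\[
u_\alpha(c)(e_{-\alpha}t)=e_{-\alpha}t-2ct-c^2 .
\]
So $\varphi$ is $U$-invariant, of weight $-2\alpha\notin pP$. A non-zero $B$-semiinvariant in $L$ is a quotient of two $B$-eigenvectors of $A$, so its weight lies in $pP$. Therefore $\varphi=0$. Now \eqref{eq:der} gives $2v(t)=v(e_{-\alpha}t)\ge v(t)$, which is \ref{it:t3}.
\end{proof}

\begin{proposition}\label{prop:Gauss}
There are $t_1,\dots,t_N\in L$, algebraically independent over $L^U$, such that $L=L^U(t_1,\dots,t_N)$ and every invariant valuation satisfies
\[
v\Big(\sum_j a_jt^j\Big)=\min_j v(a_j),\qquad a_j\in L^U .
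\]
\end{proposition}

\begin{proof}
We use induction on the semisimple rank. We may replace $G$ by the simply connected cover of its derived group, and we may assume that it acts non-trivially on $A$. If all weights of $A$ lie in $pP$, then all root vectors act as zero, so the action factors through the Frobenius morphism. Dividing by it changes neither $L^U$ nor the invariant valuations, and it divides the weights by $p$. So we may assume that Lemma~\ref{lem:t} applies. Let $\alpha$, $f$, $t$ be as there.

Let $Q\supseteq B$ be the maximal parabolic subgroup whose unipotent radical $Q_u$ contains $U_\alpha$. Every root $\beta\ne\alpha$ of $Q_u$ has the form $\beta'+\gamma$, with $\gamma$ simple and $\beta'$ a root of $Q_u$. Fix such decompositions and define recursively
\[
t_\alpha=t,\qquad t_\beta=e_{-\gamma}t_{\beta'} .
\]
Then $t_\beta$ has weight $-\beta$ and lies in the degree zero part $A_{(f)}$ of $A_f$. By \eqref{eq:der}, $v(t_\beta)\ge0$.

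By Lemma~\ref{lem:t} we have $\Dist(B)t=kt+k$, hence $\Dist(G)t=\Dist(U^-)t+k$. In this module the zero weight space is $k$, and all other weights have negative height. So if $\delta\ne\beta$ is a positive root whose height is at least that of $\beta$, then $U_\delta$ fixes $t_\beta$. For the same reason,
\[
u_\beta(c)t_\beta=t_\beta+\kappa_\beta c\quad\text{with }\kappa_\beta=e_\beta t_\beta\in k .
\]
Since $e_\beta t_{\beta'}=0$, we have $\kappa_\beta=[e_\beta,e_{-\gamma}]t_{\beta'}$. This is $\kappa_{\beta'}$ times a structure constant in $\{\pm1,\pm2,\pm3\}$. So all $\kappa_\beta$ are non-zero.

Order the roots $\beta_1,\beta_2,\dots$ of $Q_u$ by decreasing height. Let $A_i\subseteq A_{(f)}$ be the ring of invariants of $U_{\beta_1},\dots,U_{\beta_i}$. The group $U_{\beta_i}$ acts rationally on $A_{i-1}$, and it acts on $x=t_{\beta_i}\in A_{i-1}$ by translations. Hence $A_{i-1}=A_i[x]$ is a polynomial ring.

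Let $F(x)=\sum_ja_jx^j$ with $a_j\in A_i$. The Hasse derivatives of $F$ are $k$-linear combinations of the translates $F(x+c)$, so their values are at least $v(F)$. By Taylor's formula, each $a_j$ is a $\ZZ[x]$-linear combination of these derivatives. As $v(x)\ge0$, we get $v(a_j)\ge v(F)$, and hence $v(F)=\min_j v(a_j)$.

So the assertion holds with $Q_u$ in place of $U$. We conclude by applying the induction hypothesis to the action of a Levi subgroup of $Q$ on $A^{Q_u}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Every $U$-invariant rational function is a quotient of $U$-invariant sections, and these are sums of $B$-eigenvectors. Hence $L^U=K(s_1,\dots,s_r)$. The monomials $s^i$ have distinct weights, so the $s_i$ are algebraically independent over $K$. Each term of a sum $\sum a_is^i$ with $a_i\in K$ is a $k$-linear combination of $T$-translates of the sum. So $v(\sum a_is^i)=\min v(a_is^i)$ for invariant $v$. Combine this with Proposition~\ref{prop:Gauss}.
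\end{proof}

\section{The skeleton}\label{sec:skeleton}

Fix $s,t$ as in Theorem~\ref{thm:mono}. Let $C$ be a smooth projective variety with function field $K$, and let $D\subset C$ be a divisor with simple normal crossings. The coordinates $s,t$ identify $L$ with the function field of
\[
Y_0=C\times(\PP^1)^r\times(\PP^1)^N .
\]
The \emph{boundary} of $Y_0$ consists of the preimage of $D$ and the divisors $s_i=0,\infty$. The group $G$ does not act on $Y_0$.

The \emph{skeleton} $\Sk=\Sk(C,D)$ is the set of $\QQ$-valued monomial valuations of $Y_0$ with respect to this boundary. It is the set of rational points of a cone complex, and its elements satisfy \eqref{eq:mono}. For a $\QQ$-valued valuation $v$, let $\rho(v)\in\Sk$ be the monomial valuation which has the same values as $v$ on the boundary components. See \cite{JM} for this retraction.

We recall the relevant facts from \cite{KKMS}. For $f\in L^\times$ the function $w\mapsto w(f)$ on $\Sk$ is piecewise linear. Given finitely many $f$, there is a regular projective subdivision on each of whose cones these functions are linear and do not change sign. It defines a smooth projective variety $Y\to Y_0$ whose boundary has simple normal crossings. The boundary components through the center of $v$ are the rays of the cone which has $\rho(v)$ in its relative interior. We call it \emph{the cone of $v$}. Note that a linear function which does not change sign on the cone of $v$, and is $\ge0$ at $\rho(v)$, is $\ge0$ on the whole cone.

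For each $f\in L^\times$ fix an expression as a quotient of two polynomials $\sum a_{ij}s^it^j$ over $K$. The non-zero $a_{ij}$ are the \emph{coefficients} of $f$, and the corresponding $a_{ij}s^i$ are its \emph{terms}. We say that $f$ is \emph{controlled at $c\in C$} if the divisors of its coefficients are supported in $D$ near $c$. It is \emph{controlled} if this holds for all $c$.

\begin{lemma}\label{lem:control}
Let $v$ be an invariant divisorial valuation, and let $f$ be controlled at the center of $v|_K$ on $C$. Then $\rho(v)(f)=v(f)$. Assume in addition that no quotient of two terms of $f$ changes sign on the cone of $v$. Then $f$ is a unit of $\cO_{Y,v}$ times a Laurent monomial in the boundary equations, and $f\in\cO_{Y,v}$ if $v(f)\ge0$.
\end{lemma}

\begin{proof}
The terms are monomials, so $v$ and $\rho(v)$ agree on them. Both valuations satisfy \eqref{eq:mono}, which gives the first claim. Divide the numerator of $f$ by a term of minimal value. The quotient lies in $\cO_{Y,v}$ and has value zero by \eqref{eq:mono}, so it is a unit. The same applies to the denominator. Hence $f$ is a unit times a quotient of two terms.
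\end{proof}

Next we show that, on the skeleton, invariance is a finite condition.

\begin{lemma}\label{lem:crit}
Let $w\in\Sk$. Let $W=\Spec k[f_1,\dots,f_m]$ be a smooth affine variety with function field $K$. Let $z_1,\dots,z_e\in k[W]$, $e\ge0$, define a smooth irreducible subscheme of codimension $e$. Assume that $w|_K$ is the monomial valuation given by positive weights on the $z_b$.
\begin{enumerate}
\item\label{it:c1} If $w\ge0$ on all sets $E(f_a)$, $E(z_b)$, $E(s_i)$, then $w$ is invariant.
\item\label{it:c2} If $K=L^G$, it suffices that $w\ge0$ on the sets $E(s_i)$.
\end{enumerate}
In particular, there is a finite set $\cE\subset L^\times$ such that $w\in\Sk$ is invariant if and only if $w\ge0$ on $\cE$.
\end{lemma}

\begin{proof}
We use Sumihiro's construction of an invariant valuation, see \cite[\S1]{Kn91}. Extend $w$ to sections by fixing a rational trivialization of $\cL$. Put
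\[
\overline w(\sigma)=\min_{\tau\in\langle\sigma\rangle}w(\tau).
\]
This equals $w(g\sigma)$ for general $g$. So $\overline w$ induces an invariant valuation of $L$, and $\overline w(\sigma)\le w(\sigma)$ for all $\sigma$. If $f=\sigma/\sigma'$ and $w\ge0$ on $E(f)$, then $\overline w$ and $w$ agree on $\sigma$ and $\sigma'$, hence on $f$.

Both valuations satisfy \eqref{eq:mono}, and they agree on the $s_i$. So it suffices to show that they agree on $K$. This is clear in case \ref{it:c2}.

In case \ref{it:c1}, let $0\ne F\in k[W]$. Then $F=\tau/\tau'$, where $\tau'$ is a product of denominators of the $f_a$. Since $\overline w(\tau')=w(\tau')$, we get $\overline w(F)\le w(F)$. On the other hand, $F$ is a $k[W]$-linear combination of monomials $z^n$ with $w(z^n)\ge w(F)$. As $\overline w\ge0$ on $k[W]$ and $\overline w(z_b)=w(z_b)$, we get $\overline w(F)\ge w(F)$.

For the last assertion, choose one such chart for each of the finitely many strata of $(C,D)$, including the open one. The conditions are necessary by \eqref{eq:inv}.
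\end{proof}

The next lemma turns a non-equivariant variety into a model.

\begin{lemma}\label{lem:realize}
Let $Y$ be a normal projective variety with function field $L$. Assume for every invariant divisorial valuation $v$ that
\begin{enumerate}
\item\label{it:r1} $\cO_{X,v}\subseteq\cO_{Y,v}$, and
\item\label{it:r2} the valuation of each height one prime of $\cO_{Y,v}$ is invariant or is that of a prime divisor of $X$.
\end{enumerate}
Then there is a model $X'$ with $\cO_{X',v}=\cO_{Y,v}$ for all these $v$.
\end{lemma}

\begin{proof}
Let $V\subset L$ be a finite-dimensional subspace defining a projective embedding of $Y$. There is a Weil divisor $H$ on $X$ such that $V\subseteq H^0(X,\cO(H))$ has no fixed component. After replacing $V$ by a power, $\cO(H)$ is linearized on the smooth locus of $X$. Then $H^0(X,\cO(H))$ is a finite-dimensional $G$-module. Let $M$ be the submodule generated by $V$. Let $X'$ be the normalized closure of the graph of $X\dashrightarrow\PP(M^*)$.

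Let $\sigma\in V$ have minimal value under $v$. By \eqref{eq:inv} it has minimal value in $M$. So $\cO_{X',v}$ is a localization of the normalization of $\cO_{X,v}[M/\sigma]$, and it contains $\cO_{Y,v}$.

For the reverse inclusion it suffices, by \ref{it:r1} and normality, to show that $u(M/\sigma)\ge0$ for the valuation $u$ of each height one prime of $\cO_{Y,v}$. Since $V/\sigma\subseteq\cO_{Y,v}$, the section $\sigma$ has minimal value in $V$ under $u$. If $u$ is invariant, we conclude by \eqref{eq:inv}. If $u$ is a prime divisor of $X$, then $\sigma$ does not vanish along it as a section of $\cO(H)$, because $V$ has no fixed component. Again $u(M/\sigma)\ge0$.
\end{proof}

\begin{definition}
The pair $(C,D)$ is \emph{retractive} if $\rho(v)$ is invariant for every invariant divisorial valuation $v$.
\end{definition}

Fix a smooth projective variety $C_1$ with function field $K$. A \emph{pair over $C_1$} is a pair $(C,D)$ as above with a birational morphism $C\to C_1$ which is an open immersion on $C\setminus D$.

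\begin{proposition}\label{prop:retr}
Assume that every finite subset of $L^\times$ is controlled on some retractive pair over $C_1$. Then the conclusion of Theorem~\ref{thm:main} holds for $X$.
\end{proposition}

\begin{proof}
Choose a finite affine cover of $X$ on which $Z$ has local equations. Let $\cF\subset L^\times$ be a finite set containing these equations and generators of the coordinate rings. Only finitely many prime divisors $\Gamma$ of $C_1\times(\PP^1)^{r+N}$ are not prime divisors of $X$. For each of them, add to $\cF$ a function $f_\Gamma$ with $\ord_\Gamma f_\Gamma\ne0$.

Let $(C,D)$ be a retractive pair over $C_1$ which controls $\cF$, and let $\cE$ be as in Lemma~\ref{lem:crit}. Choose a regular projective subdivision of $\Sk$ on whose cones the elements of $\cE$, and all quotients of two terms of an element of $\cF$, are linear and do not change sign. Let $Y$ be the corresponding variety.

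Let $v$ be an invariant divisorial valuation. Since $\rho(v)$ is invariant, it is $\ge0$ on $\cE$. So the same holds for all rays of the cone of $v$. Therefore \emph{all boundary components of $Y$ through the center of $v$ are invariant valuations}.

By Lemma~\ref{lem:control} we have $\cO_{X,v}\subseteq\cO_{Y,v}$. A prime divisor of $Y$ outside the boundary is a prime divisor of $C_1\times(\PP^1)^{r+N}$. If it is one of the $\Gamma$, then it misses the center of $v$, because $f_\Gamma$ is a monomial there. So Lemma~\ref{lem:realize} applies and gives a model $X'$.

Let $D'$ be the union of those prime divisors of $X'$ which are invariant boundary components of $Y$. At each $G$-point, the pair $(X',D')$ has the same local ring and the same divisor as $Y$ with its boundary. So $X'$ is smooth and $D'$ has simple normal crossings at all $G$-points, hence everywhere. The local equations of $Z$ are monomials at all $G$-points. So the preimage of $Z$ is a union of components of $D'$.
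\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{it:c}]
The general orbit is spherical, so $K=L^G$. In dimension at most three, every projective variety has a projective resolution, and every divisor on a smooth projective variety has a projective embedded resolution \cite{CP}. So $C_1$ exists, and any finite subset of $L^\times$ is controlled on some pair over $C_1$. We may assume that the subset contains all $E(s_i)$. By \eqref{eq:inv} and Lemma~\ref{lem:control}, $\rho(v)\ge0$ on these sets for every invariant divisorial $v$. So the pair is retractive by Lemma~\ref{lem:crit}\ref{it:c2}, and Proposition~\ref{prop:retr} applies.
\end{proof}

\begin{remark}
The bound $c(X)\le3$ enters only through \cite{CP}. For $p\ge5$ and spherical general orbits, the proof reduces equivariant resolution of $X$ to ordinary projective and embedded resolution in dimension $c(X)$.
\end{remark}

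\section{Complexity two}\label{sec:two}

Now let $c(X)=2$, and let $C_1$ be a smooth projective surface with function field $K$. In general $G$ does not preserve $K$, so blowing up $C_1$ is not an equivariant operation. The following lemma is our remedy.

\begin{lemma}\label{lem:surface}
Let $v$ be invariant, and let $R_1\subseteq R$ be local rings of $v$. Assume that $R_1$ is normal, stable and of dimension at most two, and that $R$ is regular. Then $R$ is stable.
\end{lemma}

\begin{proof}
We have $\dim R\le\dim R_1$. If $\dim R\le1$, then $R=\cO_v$ is stable. So let both rings have dimension two.

By Lipman \cite{Li78}, $\Spec R_1$ has a desingularization having $R$ as one of its local rings: take a proper birational scheme over $R_1$ on which $R$ occurs, and resolve it without changing its regular locus. By \cite[Cor.~27.3]{Li69}, there is a unique minimal desingularization, and it is dominated by every other one. Let $R_2\subseteq R$ be its local ring at the center of $v$.

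The group $G(k)$ acts on $R_1$ by automorphisms and fixes $v$. By uniqueness, $R_2$ is stable. By Abhyankar's factorization theorem \cite[Thm.~3]{Ab}, $R$ is an iterated quadratic transform of $R_2$, necessarily along $v$. A quadratic transform of a stable ring along an invariant valuation is stable.
\end{proof}

\begin{proposition}\label{prop:two}
Every finite set $\cF\subset L^\times$ is controlled on some retractive pair over $C_1$.
\end{proposition}

\begin{proof}
\emph{Construction of the pair.} Choose a finite affine cover of $C_1$ and non-zero generators of the coordinate rings. We call them \emph{chart functions}. For a chart function $f=\sigma/\sigma'$ and $g\in G$, put
\[
\delta_g(f)=(gf-f)\,\frac{g\sigma'}{\sigma'}=\frac{(g\sigma)\sigma'-\sigma(g\sigma')}{\sigma'^2}.
\]
These functions span a finite-dimensional space. Let $\Delta(f)$ be a basis chosen among them. Enlarge $\cF$ so that it contains all $E(s_i)$ and $E(t_j)$, and $E(f)$ and $\Delta(f)$ for all chart functions $f$. Let $(C_2,D_2)$ be a pair over $C_1$ which controls $\cF$.

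Let $\Gamma$ be a component of $D_2$ which is not contracted in $C_1$. Choose an affine open set $W\subseteq C_2$ meeting $\Gamma$, in which $\Gamma$ is defined by one equation $z$. Choose generators $f_a$ of $k[W]$. The elements of $E(z)$ and of the $E(f_a)$ are controlled at all but finitely many points of $\Gamma$. Blow up these points, for all such $\Gamma$, and also blow up all nodes of $D_2$. Let $C$ be the resulting surface and $D$ the preimage of $D_2$. This pair still controls $\cF$, and every node of $D$ lies on a curve contracted in $C_1$.

Let $v$ be an invariant divisorial valuation, let $c\in C$ be the center of $v|_K$, and put $w=\rho(v)$. We show that $w$ is invariant. There are three cases.

\emph{Case 1: $c\notin D$.} Then $w|_K$ is trivial. By \eqref{eq:inv} and Lemma~\ref{lem:control}, $w\ge0$ on the sets $E(s_i)$, and on $E(f)$ for all chart functions. Apply Lemma~\ref{lem:crit} to a chart of $C_1$, with $e=0$.

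\emph{Case 2: $c\in D$ lies on no contracted curve.} Then $c$ lies on a single component $\Gamma$, and $w|_K$ is a positive multiple of $\ord_\Gamma$. The point $c$ was not blown up, so the elements of the sets $E(z)$, $E(f_a)$ chosen for $\Gamma$ are controlled at $c$. Again Lemmas~\ref{lem:control} and~\ref{lem:crit} apply.

\emph{Case 3: $c$ lies on a curve which is contracted to a point $c_1\in C_1$.} Choose a regular subdivision of $\Sk$ in which $w$ spans a ray, and put $R=\cO_{Y,v}$. This is a regular local ring. Exactly one boundary component $x=0$ passes through its closed point, and $w$ is a positive multiple of $\ord_x$. The cone of $v$ is a ray, so Lemma~\ref{lem:control} shows that
\begin{equation}\label{eq:inR}
\cF\cap\cO_v\subseteq R .
\end{equation}

Take a chart containing $c_1$. The functions $f-f(c_1)$, where $f$ runs through its chart functions, generate the maximal ideal of $c_1$. Let $z=f-f(c_1)$ be one of minimal value under $v$. The morphism $C\to C_1$ factors through the blow-up of $c_1$, so $z$ generates the pull-back of this ideal at $c$. Hence its divisor near $c$ is supported on contracted curves, which belong to $D$. Therefore
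\begin{equation}\label{eq:z}
z=x^b\cdot(\text{unit of }R),\qquad b>0 .
\end{equation}

We claim that $E(z)\subseteq R$ for the presentation $z=(\sigma-f(c_1)\sigma')/\sigma'$. By \eqref{eq:inR}, all $g\sigma'/\sigma'$ are units of $R$. For $\delta=\delta_g(f)\in\Delta(f)$, invariance of $v$ gives
\[
v(\delta)=v(gz-z)\ge v(z).
\]
By Lemma~\ref{lem:control}, $\delta$ is a unit times a power of $x$. So $\delta/z\in R$. By linearity, $\delta_g(f)/z\in R$ for all $g$. It follows that $gz/z\in R$ for all $g$. The elements of $E(z)$ have the form $g\sigma'/\sigma'$ or $(gz/z)(g\sigma'/\sigma')$, which proves the claim.

Let $A$ be the $k$-algebra generated by the following elements:
\begin{itemize}
\item the chart functions $f'$ of the chosen chart, and the $t_j$;
\item the Laurent monomials in $z,s_1,\dots,s_r$ of non-negative value;
\item the sets $E(f')$, $E(t_j)$, $E(s_i)$ and $E(z)$.
\end{itemize}
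It is finitely generated, because $v$ is discrete. It has fraction field $L$, and it is contained in $R$ by \eqref{eq:inR}, \eqref{eq:z} and the claim. Let $R_1\subseteq R$ be the localization of its normalization at the center of $v$. By Lemma~\ref{lem:pure}, $R_1$ is stable and $z$ is pure in $R_1$.

Since $v(z)>0$, there are integers $a>0$ and $b_i$ with $v(s_i^a/z^{b_i})=0$. By \eqref{eq:mono}, the residues of these $r$ functions and of $t_1,\dots,t_N$ are algebraically independent over $k$. As $\dim X=2+r+N$, we get $\dim R_1\le2$.

By Lemma~\ref{lem:surface}, $R$ is stable. Since $z$ is pure, \eqref{eq:z} shows that $G$ preserves the prime ideal $xR$. Hence $\ord_x$ is invariant, and so is $w$.
\end{proof}

Propositions~\ref{prop:retr} and~\ref{prop:two} prove Theorem~\ref{thm:main}\ref{it:b}. This completes the proof of Theorem~\ref{thm:main}.

\section{Consequences and examples}\label{sec:examples}

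\begin{proof}[Proof of Corollary~\ref{cor:hom}]
Embed $G/H$ as an open orbit in a projective $G$-variety $X$, and apply Theorem~\ref{thm:main} to $Z=X\setminus(G/H)$. The open set over which $\pi$ is an isomorphism is $G$-stable, so it contains $G/H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:four}]
If the general $B$-orbit has dimension at least two, then $c(X)\le2$. Otherwise it is a curve, so $c(X)\le3$, and it suffices to show that the general $G$-orbit is spherical.

If $U$ acts trivially, then $G$ acts through a torus and this is clear. If not, the general $B$-orbit is a $U$-orbit, so it contains a $T$-fixed point. A $G$-orbit contains only finitely many $T$-fixed points. Hence a general $G$-orbit contains a dense $B$-orbit.
\end{proof}

Two examples show why Section~\ref{sec:one} needs a method different from that of the later sections. In both, $p=2$ and $\SL(2)$ acts linearly on $k[a,b]$, with $a$ invariant under $U$. The span of $a^2,b^2$ is a submodule, and $ab$ is invariant modulo this submodule.

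\begin{example}
Let $L\subset k(a,b)$ be generated by the span of $a^4,a^2b^2,b^4$ and by the quotients of elements of the span of $a^2,b^2,ab+1$. Both spans are submodules, so $L$ is the function field of a spherical $\SL(2)$-variety. Put $z=(ab+1)/a^2$. Then $b^2/a^2=z^2+a^{-4}$, so $L=k(a^4,z)$ and $L^U=k(a^4)$.

The order of vanishing at the origin is an invariant valuation $v$. It takes values in $4\ZZ$ on $L^U$, but $v(z)=-2$. So Theorem~\ref{thm:mono} fails for $p=2$.
\end{example}

\begin{example}
Let $G=\SL(2)\times\SL(2)$ act on $k[a_1,b_1,a_2,b_2]$. The elements $u_i=a_i^2$, $v_i=b_i^2$ and $w=a_1b_1+a_2b_2$ generate a $G$-stable subalgebra. Its spectrum is the spherical variety
\[
w^2=u_1v_1+u_2v_2 .
\]
Let $X$ be the closure of the graph of its rational map to $\PP^1\times\PP^1$ given by $(u_1:v_1)$ and $(u_2:v_2)$. With $y_i=v_i/u_i$, it is covered by the translates of the chart
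\[
w^2=u_1^2y_1+u_2^2y_2 .
\]
This hypersurface is singular exactly along $u_1=u_2=w=0$, so it is normal. The colors are the divisors $y_i=\infty$. They contain no $G$-orbit, so $X$ is a toroidal spherical embedding.

The weights of $u_1,u_2$ form a basis of the weight lattice. The valuations of the two $G$-stable divisors $u_i=0$ form the dual basis. Thus $X$ belongs to a unimodular cone, and yet it is singular. Moreover, the orbit closure $u_2=0$ is given by $w^2=u_1^2y_1$ and is not normal. So the question on normality raised in \cite{Kn14b} has a negative answer for $p=2$, at least when the generic stabilizer is allowed to be non-reduced.
\end{example}

\begin{remark}
We do not know whether Theorem~\ref{thm:main}\ref{it:b} holds for $p=2,3$. In higher complexity one meets the general resolution problem. Let $\Gamma\subset\SL(2)$ be cyclic of order $p$, and let $Y$ be a quasi-projective $\Gamma$-variety. Then $\SL(2)\times^\Gamma Y$ has complexity $\dim Y+1$, and an equivariant resolution of it restricts to a $\Gamma$-equivariant resolution of $Y$. So complexity four includes wild actions on threefolds, and complexity five includes resolution of arbitrary quasi-projective fourfolds.
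\end{remark}

\end{document}
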